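\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\ls{\lesssim}
\def\la{\langle} \def\ra{\rangle}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Sp{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}} \newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}} \newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}} \newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition} \newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition} \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark} \newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Dirac-Klein-Gordon system with large data]{On global existence and uniqueness for the Dirac-Klein-Gordon system with large data}
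\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirac-Klein-Gordon system in dimension three has a global weak solution, unique in a scale-invariant class, for all data of finite charge and finite scalar energy. There is no condition on the size or symmetry of the data, or on the masses. The solution has at most finitely many singular points in space-time, and each of them absorbs a charge of at least $4\pi$. We also exclude blow-up at the self-similar rate.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

In Yukawa's description of nuclear forces, nucleons interact through a meson field which they themselves generate, see \cite{BjDr}. The classical field equations of this model form the Dirac-Klein-Gordon system
\begin{equation}\label{DKG}
\left\{\begin{aligned}
&(-i\gamma^\mu\partial_\mu+M)\psi=\phi\psi,\\
&(\Box+m^2)\phi=\psi^\dag\gamma^0\psi
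\end{aligned}\right.
\end{equation}
for a spinor $\psi:\R^{1+3}\to\C^4$ and a scalar $\phi:\R^{1+3}\to\R$. Here $M,m\geq0$, $\Box=\partial_t^2-\Delta$, and, in terms of the Pauli matrices $\sigma^j$,
\[
\gamma^0=\begin{pmatrix}I_2&0\\0&-I_2\end{pmatrix},\qquad
\gamma^j=\begin{pmatrix}0&\sigma^j\\-\sigma^j&0\end{pmatrix}.
\]
We prescribe the data
\begin{equation}\label{eq:data}
(\psi,\phi,\partial_t\phi)|_{t=0}=(\psi_0,\phi_0,\phi_1).
\end{equation}
Put $\alpha^j=\gamma^0\gamma^j$, $\beta=\gamma^0$ and $\la u,v\ra=u^\dag v$. For smooth solutions the current
\[
J_\psi=\big(|\psi|^2,\la\psi,\alpha\psi\ra\big)
\]
has vanishing space-time divergence, $\Div J_\psi=0$, so the charge $\|\psi(t)\|_{L^2}^2$ is conserved.

The central problem for \eqref{DKG} is whether large solutions exist for all time. There are two obstacles. The conserved energy has no sign. The charge has a sign, but it is critical: the space $L^2\times\dot H^{\frac12}\times\dot H^{-\frac12}$ is invariant under the scaling of the massless system. In dimensions one and two the charge is subcritical, and the problem was solved by Chadam \cite{Ch} and by Gr\"unrock and Pecher \cite{GrPe}, respectively.

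In dimension three, D'Ancona, Foschi and Selberg \cite{DaFoSe} found the full null structure and proved local well-posedness in $H^\eps\times H^{\frac12+\eps}\times H^{-\frac12+\eps}$ for all $\eps>0$. Global results for small, smooth data go back to Bachelot \cite{Ba}. Bejenaru and Herr \cite{BH} proved global well-posedness and scattering for small data in the spaces of \cite{DaFoSe} when $2M>m>0$. Small critical data with additional angular regularity were treated by Wang \cite{Wa} and by Candy and Herr \cite{CH1}, and small localized data with $M>0=m$ by Borges \cite{Bo}.

Large global solutions have been obtained in perturbative situations. Chadam and Glassey \cite{ChGl} found data for which $\psi^\dag\gamma^0\psi$ vanishes identically, and Candy and Herr \cite{CH3} treated a neighbourhood of these. Cai, Dong, Li and Zhao \cite{CDLZ} allow a large scalar field if the spinor is small in weighted norms and $M=0<m$. There are also scattering results which are conditional on space-time bounds \cite{CH2}. We refer to \cite{Bo} for a recent account. For general large data, we are not aware of a global existence result for any notion of solution.

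In this paper we construct global solutions for all data. We measure the scalar field by its integrals along timelike curves $\gamma(t)=(t,x(t))$, $|\dot x|<1$, with respect to proper time $ds=(1-|\dot x|^2)^{\frac12}dt$. To cover locally integrable functions we insert a standard mollifier $\eta_\eps$ on $\R^{1+3}$ and put
\begin{equation}\label{eq:P}
\|V\|_{\cP}=\sup_{\eps>0}\,\sup_\gamma\int_\gamma|V|*\eta_\eps\,ds,\qquad
\|V\|_{\cP(I)}=\|\one_{I\times\R^3}V\|_{\cP}.
\end{equation}
This norm is Lorentz invariant, and it is invariant under the scaling of $\phi$.

\begin{defn}\label{def:sol}
A \emph{charge class solution} on $[0,T)$ is a pair $(\psi,\phi)$ of weakly continuous maps $[0,T)\to L^2(\R^3)$ which solves \eqref{DKG}-\eqref{eq:data} in the sense of distributions, and such that
\begin{enumerate}
\item[a)] $\Div J_\psi\leq0$ in $(0,T)\times\R^3$;
\item[b)] for every $t\in[0,T)$ there is $\delta>0$ with $\|\phi\|_{\cP([t,t+\delta])}<\infty$.
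\end{enumerate}
\end{defn}

Condition a) says that charge is never created. Since $\|\phi\|_\cP\leq\|\phi\|_{L^1_tL^\infty_x}$, the classical solutions in high Sobolev spaces belong to this class. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $M,m\geq0$. For all
\[
\psi_0\in L^2(\R^3;\C^4),\qquad(\phi_0,\phi_1)\in H^1(\R^3;\R)\times L^2(\R^3;\R),
\]
the Cauchy problem \eqref{DKG}-\eqref{eq:data} has exactly one charge class solution on $[0,\infty)$. There is a finite, possibly empty, set $\cZ\subset(0,\infty)\times\R^3$ with the following properties.

{\it i)} We have
\[
\Div J_\psi=-\sum_{z\in\cZ}q_z\delta_z,\qquad q_z\geq4\pi,\qquad\#\cZ\leq\frac{1}{4\pi}\|\psi_0\|_{L^2}^2.
\]

{\it ii)} Every point outside $\cZ$ has a neighbourhood in which $\phi$ has finite $\cP$-norm and $\psi$ agrees with a function in $C(\R;L^2)$.

{\it iii)} If $\cZ$ does not meet $[0,T]\times\R^3$, then the same holds for all nearby data, and $(\psi,\phi)\in C([0,T];L^2)\times\cP([0,T])$ depends smoothly on the data.

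{\it iv)} If the data are $C^\infty$, then the solution is $C^\infty$ outside the solid forward light cones with vertices in $\cZ$.
\end{thm}

An analogous statement holds for negative times. The form of the theorem is modelled on Struwe's result \cite{Str} for the harmonic map heat flow on surfaces, with the charge in the role of the Dirichlet energy.

We do not know whether $\cZ$ can be non-empty, so global regularity for all smooth data is not proved here. Theorem \ref{thm:main} shows that it can fail only through the concentration of a charge of at least $4\pi$ at a point, that this happens at most finitely often in the entire future, and that the solution continues uniquely afterwards. Our second result rules out the simplest way for such a concentration to occur.

\begin{thm}\label{thm:type}
Let the data belong to $H^k$ for all $k$. If $\cZ$ is non-empty and $T$ is the earliest time of a point in $\cZ$, then
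\[
\limsup_{t\uparrow T}\,(T-t)^2\|\psi(t)\|_{H^2}=\infty.
\]
\end{thm}

The key observation is an exact identity. For a free massless Dirac wave, the integrand in Kirchhoff's formula for $\Box^{-1}\la\psi,\beta\psi\ra$ becomes a total derivative along the light cone after integration in the angles. The primitive is a quadratic form built from the inverse of the Dirac operator on $\Sp^2$. In the presence of a real potential $V$ we apply this identity along a foliation adapted to $V$. The outcome is that solutions of $(\partial_t+\alpha\cdot\nabla)\psi=iV\beta\psi$ satisfy
\begin{equation}\label{eq:intro}
\big\|\Box^{-1}\la\psi,\beta\psi\ra\big\|_{\cP}\leq\frac{\|\psi(0)\|_{L^2}^2}{4\pi}\big(1+\|V\|_{\cP}\big).
\end{equation}
The right hand side is linear in $V$, which gives the threshold $4\pi$. A second estimate bounds the future $\cP$-norm of the field emitted in the past by the charge alone, however singular the past may be. This allows us to restart the evolution at a singular time without knowing that $\phi$ lies in a critical Sobolev space at that time.

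Several ingredients have precedents. The combination of Kirchhoff's formula with a flux bound on cones is due to Eardley and Moncrief \cite{EM}. The algebraic cancellation is that of \cite{DaFoSe}, used here in physical space. For other physical space approaches to null forms see \cite{KRT} and, for spinors, \cite{Li}. Our flux norm is related to the null frame energies of Tataru \cite{Ta}, which were adapted to Dirac equations in \cite{BH2,BC}. The norm \eqref{eq:P} is a Lorentz invariant strengthening of the reversed norm $L^\infty_xL^1_t$ of \cite{BG}. Lemma \ref{lem:clock} is a version of the relation between Lorentzian distance and steep time functions, cf.\ \cite{MS}.

The paper is organized as follows. Section \ref{sect:red} contains the algebraic preparations and the identity on light cones. In Section \ref{sect:fs} we introduce the function spaces and solve the linear Dirac equation with a potential in $\cP$. In Section \ref{sect:nl} we prove the two estimates for the scalar field and then Theorems \ref{thm:main} and \ref{thm:type}.

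\section{Reductions}\label{sect:red}

\subsection{Notation}
We write $A\ls B$ if $A\leq cB$ with an absolute constant, and $A\ls_TB$ if $c$ may depend on $T$ and the masses. The spatial gradient is $\nabla$, and $\partial=(\partial_t,\nabla)$. The mollifier $\eta_\eps\geq0$ is supported in the ball of radius $\eps$, and $f_\eps=f*\eta_\eps$. For a time interval $I$ we write $\one_I$ for the indicator function of $I\times\R^3$.

A \emph{curve} is a piecewise smooth map $\gamma(t)=(t,x(t))$ on a compact interval whose velocity $v=\dot x$ satisfies $\sup|v|<1$. For $I=[t_0,t_1]$ and a ball $B=B(x,r)$, $0<r\leq\infty$, we define the truncated cone
\[
C(B,I)=\{(t,y):t\in I,\ |y-x|<r-(t-t_0)\}.
\]
Let $E_m$ be convolution with the forward fundamental solution of $\Box+m^2$. In particular,
\begin{equation}\label{eq:kirch}
E_0f(t,x)=\frac1{4\pi}\int_0^\infty\int_{\Sp^2}f(t-r,x+r\omega)\,r\,d\omega dr .
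\end{equation}
The backward light cones with vertices on a curve are disjoint. Hence the map $(t,r,\omega)\mapsto y=(t-r,x(t)+r\omega)\in\R^{1+3}$ is injective for $r>0$, and computing its Jacobian gives
\begin{equation}\label{eq:jac}
dy=(1+v\cdot\omega)\,r^2\,dt\,dr\,d\omega .
\end{equation}

\subsection{Setup of the system and null structure}
The matrices $\alpha^1,\alpha^2,\alpha^3,\beta$ are Hermitian, anticommute with each other, and have square $I_4$. Put
\[
\cD=\partial_t+\alpha\cdot\nabla,\qquad\rho(\psi_1,\psi_2)=\la\psi_1,\beta\psi_2\ra,\qquad\rho(\psi)=\rho(\psi,\psi).
\]
Let $\phi^{\lin}$ be the free Klein-Gordon wave with data $(\phi_0,\phi_1)$. With $V=\phi-M$, the Cauchy problem becomes
\begin{equation}\label{DKGf}
\left\{\begin{aligned}
&\cD\psi=iV\beta\psi,\qquad\psi(0)=\psi_0,\\
&V=\phi^{\lin}-M+E_m\big(\one_{[0,\infty)}\rho(\psi)\big).
\end{aligned}\right.
\end{equation}

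For $\omega\in\Sp^2$ consider the orthogonal projections $P_\pm=\frac12(I_4\pm\alpha\cdot\omega)$. The null structure is the relation $\beta P_\pm=P_\mp\beta$. Let
\[
\Gamma=\{n=(n_0,n')\in\R^{1+3}:n_0\geq|n'|\}.
\]
For $n\in\Gamma$ put $\alpha(n)=n_0I_4+\alpha\cdot n'\geq0$, so that $n\cdot J_u=\la u,\alpha(n)u\ra$ for $u\in\C^4$, and
\begin{equation}\label{eq:len}
|n|_\Gamma=(n_0^2-|n'|^2)^{\frac12}=\inf_{|v|<1}\frac{n_0+v\cdot n'}{(1-|v|^2)^{\frac12}}.
\end{equation}

\begin{lem}\label{lem:alg}
Let $n\in\Gamma$ and $u,\xi\in\C^4$. Then
\begin{equation}\label{eq:null}
|n|_\Gamma\,|\la u,\beta\xi\ra|\leq(n\cdot J_u)^{\frac12}(n\cdot J_\xi)^{\frac12}.
\end{equation}
For $\omega\in\Sp^2$ put $\kappa=n_0-\omega\cdot n'$ and $n^\perp=n'-(\omega\cdot n')\omega$. Then
\begin{align}
P_-\alpha(n)u&=\kappa P_-u+(\alpha\cdot n^\perp)P_+u,\label{eq:block}\\
\kappa\,n\cdot J_u&=|P_-\alpha(n)u|^2+|n|_\Gamma^2\,|P_+u|^2.\label{eq:schur}
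\end{align}
\end{lem}
\begin{proof}
We have $\alpha(n)=(n_0+\omega\cdot n')P_++\kappa P_-+\alpha\cdot n^\perp$, and $\alpha\cdot n^\perp$ exchanges the ranges of $P_+$ and $P_-$. This gives \eqref{eq:block}. Expanding both sides gives \eqref{eq:schur}, because $\kappa(n_0+\omega\cdot n')=|n|_\Gamma^2+|n^\perp|^2$. For \eqref{eq:null}, choose $\omega$ with $n^\perp=0$ and apply the Cauchy-Schwarz inequality to $|\la u,\beta\xi\ra|\leq|P_+u||P_-\xi|+|P_-u||P_+\xi|$.
\end{proof}

Let $\nabla_\omega$ be the tangential gradient on $\Sp^2$, and define on $L^2(\Sp^2;\C^4)$
\[
\cK=\alpha\cdot\nabla_\omega-\alpha\cdot\omega .
\]
From $\nabla_\omega^*=-\nabla_\omega+2\omega$ and $\alpha\cdot\nabla_\omega(\alpha\cdot\omega)=2I_4$ we obtain
\begin{equation}\label{eq:K}
\cK^*=-\cK,\qquad\cK P_\pm=P_\mp\cK,\qquad\cK\beta=-\beta\cK .
\end{equation}

\begin{lem}\label{lem:sphere}
The operator $\cK$ is invertible, and $\beta\cK^{-1}$ is self-adjoint. For $|v|<1$ and $w(\omega)=1+v\cdot\omega$,
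\begin{equation}\label{eq:sphere}
(1-|v|^2)^{\frac12}\Big|\int_{\Sp^2}\la g,\beta\cK^{-1}h\ra\,d\omega\Big|
\leq\|w^{\frac12}g\|_{L^2(\Sp^2)}\|w^{\frac12}h\|_{L^2(\Sp^2)}.
\end{equation}
\end{lem}
\begin{proof}
With $L=-i\omega\times\nabla_\omega$, the operator $-(\alpha\cdot\omega)\cK$ is the direct sum of two copies of $D=\sigma\cdot L+1$. This is the Dirac operator of the round metric $g_0$ on $\Sp^2$. We use two classical facts, see \cite{Hi} and \cite[Chapters 1 and 2]{Gi}. The spectrum of $D$ is $\{\pm1,\pm2,\dots\}$. For smooth $\Omega>0$, the Dirac operator of the metric $\Omega^2g_0$ is unitarily equivalent to $\Omega^{-\frac12}D\Omega^{-\frac12}$ on $L^2(\Sp^2,d\omega)$.

The first fact and \eqref{eq:K} give the first two claims. Now take $\Omega=(1-|v|^2)^{\frac12}/w$. Then $\Omega^2g_0$ is the pull-back of $g_0$ by the M\"obius map induced by a Lorentz boost, so it is isometric to $g_0$. Therefore $\|\Omega^{\frac12}\cK^{-1}\Omega^{\frac12}\|_{L^2\to L^2}=1$, which is \eqref{eq:sphere}.
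\end{proof}

\begin{rmk}
Up to an absolute constant, \eqref{eq:sphere} also follows from H\"older's inequality, the embedding $H^{\frac12}(\Sp^2)\subset L^4(\Sp^2)$ and $\int\Omega^2d\omega=4\pi$. Conformal covariance is needed only for the explicit threshold in Theorem \ref{thm:main}.
\end{rmk}

\subsection{Light cone analysis}\label{subsect:cone}
Let $\psi$ be any smooth spinor field and $F=\cD\psi$. Let $\theta$ be a smooth function which vanishes on $\{t=0\}$ and whose gradient $n=\partial\theta$ lies in the interior of $\Gamma$. Fix $z=(t,x)$ with $t>0$. We cut the backward light cone of $z$ by the level sets of $\theta$: for $0\leq\sigma\leq\theta(z)$, define $R=R(\sigma,\omega)\in[0,t]$ by
\[
\theta(t-R,x+R\omega)=\sigma.
\]
Evaluate $n,\psi,F$ at $(t-R,x+R\omega)$ and define $\kappa>0$ and $n^\perp$ as in Lemma \ref{lem:alg}. By the implicit function theorem $R$ is smooth, and
\begin{equation}\label{eq:R}
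\partial_\sigma R=-\kappa^{-1},\qquad\nabla_\omega R=R\kappa^{-1}n^\perp .
\end{equation}
Put
\[
G(\sigma,\omega)=R\kappa^{-1}P_-\alpha(n)\psi,\qquad H(\sigma,\omega)=R\kappa^{-1}P_-F .
\]
Note that $G(0,\omega)=tP_-\psi(0,x+t\omega)$.

\begin{lem}\label{lem:cone}
With $\Phi=E_0(\one_{[0,\infty)}\rho(\psi))$ we have
\[
4\pi\Phi(z)=\int_{\Sp^2}\la G,\beta\cK^{-1}G\ra\big|_{\sigma=0}\,d\omega
+2\re\int_0^{\theta(z)}\!\!\int_{\Sp^2}\la G,\beta\cK^{-1}H\ra\,d\omega d\sigma .
\]
\end{lem}
\begin{proof}
For $y=r\omega\in\R^3$ put $u(y)=\psi(t-|y|,x+y)$, and restrict $F$ to the cone in the same way. The chain rule gives $\alpha\cdot\nabla_yu=F-2P_+\partial_t\psi$. In polar coordinates,
\[
\alpha\cdot\nabla_y=(\alpha\cdot\omega)(\partial_r+r^{-1})+r^{-1}\cK .
\]
Applying $rP_-$ and using \eqref{eq:K}, we obtain an equation which involves only derivatives tangent to the cone:
\[
\cK P_+u=\partial_r(rP_-u)+rP_-F .
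\]
We integrate it over $0<r<R(\sigma,\omega)$. When $\cK$ is moved out of the integral, it also differentiates the upper limit. By \eqref{eq:R} and \eqref{eq:block},
\begin{align*}
\cK\int_0^RP_+u\,dr&=RP_-\psi+(\alpha\cdot\nabla_\omega R)P_+\psi+\int_0^RrP_-F\,dr\\
&=G+\int_0^RrP_-F\,dr .
\end{align*}
Differentiation in $\sigma$ yields
\[
\partial_\sigma G=-\cK(\kappa^{-1}P_+\psi)+H .
\]
The matrix $(\alpha\cdot n^\perp)\beta$ is skew-Hermitian, so \eqref{eq:block} gives
\[
2\re\la G,\beta P_+\psi\ra=2R\re\la P_-\psi,\beta P_+\psi\ra=R\rho(\psi).
\]
Since $\beta\cK^{-1}$ is self-adjoint, it follows that
\[
\frac{d}{d\sigma}\int_{\Sp^2}\la G,\beta\cK^{-1}G\ra\,d\omega
=-\int_{\Sp^2}R\kappa^{-1}\rho(\psi)\,d\omega+2\re\int_{\Sp^2}\la G,\beta\cK^{-1}H\ra\,d\omega .
\]
Integrate over $0<\sigma<\theta(z)$. At $\sigma=\theta(z)$ we have $R=0$ and $G=0$. By \eqref{eq:R} and \eqref{eq:kirch}, the first term on the right contributes $-4\pi\Phi(z)$.
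\end{proof}

\section{Function spaces and linear estimates}\label{sect:fs}

We use three spaces: $\cP$ for potentials, $\cS$ for spinors and $\cN$ for source terms. Throughout, $I=[t_0,t_1]$ is a compact interval. The space $\cP(I)$ consists of the locally integrable functions on $I\times\R^3$, extended by zero, for which \eqref{eq:P} is finite.

\begin{lem}\label{lem:P}
{\it i)} For Borel functions, $\|V\|_\cP\leq\sup_\gamma\int_\gamma|V|\,ds$.

{\it ii)} The norm is lower semicontinuous under convergence in $L^1_{loc}$, and $\int_{\R\times B}|V|\leq|B|\,\|V\|_\cP$ for every ball $B$. In particular, $\cP(I)$ is a Banach space.

{\it iii)} If $V$ is supported in $I\times\R^3$ and $C_x=C(B(x,4|I|),I)$, then
\begin{equation}\label{eq:loc}
\|V\|_\cP=\sup_{x\in\R^3}\|\one_{C_x}V\|_\cP .
\end{equation}
\end{lem}
\begin{proof}
Translates of curves are curves, so i) follows from Tonelli's theorem. Fatou's lemma gives the semicontinuity, and the bound in ii) follows by averaging over vertical lines. Next, $(|V|_{\eps'})_\eps\to|V|_\eps$ locally uniformly as $\eps'\to0$. Hence
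\[
\int_\gamma|V|_\eps\,ds\leq\liminf_{\eps'\to0}\,\sup_{\gamma'}\int_{\gamma'}|V|_{\eps'}\,ds ,
\]
and in \eqref{eq:P} it suffices to consider $\eps<|I|/2$. For such $\eps$, the integral $\int_\gamma|V|_\eps ds$ involves $V$ only on a single set $I\times B(x,3|I|)\subset C_x$. This proves iii).
\end{proof}

A field $n\in L^1_{loc}(\R^{1+3};\Gamma)$ is called a \emph{clock of length $A$} if there is a measurable function $\tau:\R^{1+3}\to[0,A]$ such that the distribution $\partial\tau-n$ maps non-negative test functions into $\Gamma$. In this case $\partial\tau_\eps-n_\eps\in\Gamma$ everywhere, so $n_\eps$ is also a clock of length $A$.

\begin{lem}\label{lem:clock}
For $V\in\cP(I)$ there is a clock $n$ of length $\|V\|_\cP$ such that $|V|\leq|n|_\Gamma$ almost everywhere and $|V_\eps|\leq|n_\eps|_\Gamma$ for all $\eps>0$.
\end{lem}
\begin{proof}
Let $\tau^\eps(z)$ be the supremum of $\int_\gamma|V|_\eps\,ds$ over all curves ending at $z$. This function is lower semicontinuous and takes values in $[0,\|V\|_\cP]$. Appending a short segment of velocity $v$ to a curve shows that
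\[
(\partial_t+v\cdot\nabla)\tau^\eps\geq(1-|v|^2)^{\frac12}|V|_\eps,\qquad|v|<1,
\]
in the sense of distributions. A weak-$*$ limit point $\tau$ of $\tau^\eps$ satisfies the same inequalities with $|V|$ on the right. Thus $\partial\tau$ is a $\Gamma$-valued Radon measure. Let $n$ be the density of its absolutely continuous part. Then $n$ is a clock, and almost everywhere $n_0+v\cdot n'\geq(1-|v|^2)^{\frac12}|V|$ for all $|v|<1$. These inequalities are preserved by mollification, and \eqref{eq:len} concludes the proof.
\end{proof}

For $\psi\in L^2_{loc}(\R^{1+3};\C^4)$ we define the flux norm
\[
\|\psi\|_\cS^2=\sup\Big\{\int n\cdot J_\psi\,dtdx:\ n\text{ is a clock of length }1\Big\}.
\]
By mollification and Fatou's lemma it is enough to consider $n=\partial\tau$ with smooth $\tau$. The choice $\tau=\tau(t)$ shows that $\|\psi\|_{L^\infty_tL^2_x}\leq\|\psi\|_\cS$. The norm is lower semicontinuous under weak convergence in $L^2_{loc}$, and $\cS$ is a Banach space.

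We define $\|F\|_\cN$ as the infimum of $\|f\|_{L^2(\R^{1+3})}$ over all $f\geq0$ for which there is a clock $n$ of length $1$ such that, almost everywhere,
\begin{equation}\label{eq:N}
|\la F,\xi\ra|\leq f\,(n\cdot J_\xi)^{\frac12}\quad\text{for all }\xi\in\C^4 .
\end{equation}
For the triangle inequality, take $n=\lambda n_1+(1-\lambda)n_2$ and $f^2=f_1^2/\lambda+f_2^2/(1-\lambda)$, and optimize in $\lambda$. We write $\cN(I)$ for the functions of finite norm supported in $I\times\R^3$. From \eqref{eq:N} we get $|F|\leq f(2n_0)^{\frac12}\in L^1_{loc}$ and, by Cauchy-Schwarz,
\begin{equation}\label{eq:Nmol}
|\la F_\eps,\xi\ra|\leq\big((f^2)_\eps\big)^{\frac12}(n_\eps\cdot J_\xi)^{\frac12}.
\end{equation}
In particular $F_\eps\in L^2$, because $n_\eps$ is bounded. None of the three norms is increased by mollification or by multiplication with an indicator function.

The definitions, Lemma \ref{lem:clock} and \eqref{eq:null} give the product estimates
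\begin{equation}\label{eq:prod}
\int|\la F,\psi\ra|\,dtdx\leq\|F\|_\cN\|\psi\|_\cS,\qquad
\|V\beta\psi\|_\cN\leq\|V\|_\cP\|\psi\|_\cS .
\end{equation}
For the second one, with $A=\|V\|_\cP$ and $n$ from Lemma \ref{lem:clock}, use the clock $n/A$ and $f=(A\,n\cdot J_\psi)^{\frac12}$.

\begin{lem}\label{lem:lin}
Let $u_0\in L^2$, $F\in\cN(I)$, and let $V\in\cP(I)$ be real. Let $u$ be the solution of $\cD u=0$ with $u(t_0)=u_0$. There is a unique $\psi\in\cS$ with
\[
\cD\psi=iV\beta\psi+F\ \text{ in }\R^{1+3},\qquad\psi=u\ \text{ for }t<t_0 .
\]
It satisfies $\psi\in C(\R;L^2)$, $\Div J_\psi=2\re\la F,\psi\ra$, and
\begin{equation}\label{eq:lin}
\|\psi\|_\cS\leq\|u_0\|_{L^2}+2\|F\|_\cN .
\end{equation}
If $F=0$, the smooth solutions $\psi^\eps$ of $\cD\psi^\eps=iV_\eps\beta\psi^\eps$ which equal $u_\eps$ for $t<t_0-\eps$ converge to $\psi$ in $L^2$ on bounded time intervals.
\end{lem}
\begin{proof}
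We first justify the charge identity. Let $\psi\in\cS$ with $\tilde F=\cD\psi\in\cN$, and let $f$ be as in \eqref{eq:N} for $\tilde F$. By \eqref{eq:Nmol}, for every measurable set $U$,
\[
\int_U|\la\tilde F_\eps,\psi_{\eps'}\ra|\leq\Big(\int_U(f^2)_\eps\Big)^{\frac12}\|\psi\|_\cS .
\]
Since $(f^2)_\eps\to f^2$ in $L^1$, Vitali's theorem shows that $\la\tilde F_\eps,\psi_{\eps'}\ra\to\la\tilde F,\psi\ra$ in $L^1(\R^{1+3})$ as $\eps,\eps'\to0$. Hence the identity $\Div J_{\psi_\eps}=2\re\la\tilde F_\eps,\psi_\eps\ra$ passes to the limit. Also, $\frac{d}{dt}\|\psi_\eps-\psi_{\eps'}\|_{L^2}^2\to0$ in $L^1(\R)$, so $\psi_\eps$ converges in $C(\R;L^2)$. By \eqref{eq:prod} this applies to $\tilde F=iV\beta\psi+F$, and the potential drops out because $\re\la iV\beta\psi,\psi\ra=0$.

For smooth $\tau$ with $0\leq\tau\leq1$ and $\partial\tau\in\Gamma$, integrating $\Div((1-\tau)J_\psi)$ gives
\begin{equation}\label{eq:flux}
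\int_{t_-}^{t_+}\!\!\int\partial\tau\cdot J_\psi\,dxdt\leq\|\psi(t_-)\|_{L^2}^2+\int_{t_-}^{t_+}\!\!\int(1-\tau)\Div J_\psi\,dxdt .
\end{equation}
Therefore $\|\psi\|_\cS^2\leq\|u_0\|_{L^2}^2+2\|F\|_\cN\|\psi\|_\cS$. This proves \eqref{eq:lin} and uniqueness.

For existence, note that $V_\eps$ and all its derivatives are bounded, by Lemma \ref{lem:P} ii), and that $F_\eps\in L^1_tL^2_x$. Let $\psi^\eps\in C(\R;L^2)$ be the solution for $V_\eps,F_\eps,u_\eps$. By \eqref{eq:flux} it lies in $\cS$, and so it satisfies the bound \eqref{eq:lin}. Along a sequence, $\psi^\eps$ converges weakly in $L^2$ on bounded time intervals to some $\psi\in\cS$. For a test spinor $\xi$ and $n$ as in Lemma \ref{lem:clock},
\[
\int_U|V_\eps|\,|\la\beta\psi^\eps,\xi\ra|\leq\|V\|_\cP^{\frac12}\|\psi^\eps\|_\cS\Big(\int_Un_\eps\cdot J_\xi\Big)^{\frac12}.
\]
Since $n_\eps\to n$ in $L^1_{loc}$, this is uniformly small if $U$ has small measure. By Egorov's theorem we may choose such a set $U$ so that on $\supp\xi\setminus U$ the function $V$ is bounded and $V_\eps\to V$ uniformly. Hence $V_\eps\beta\psi^\eps\to V\beta\psi$ in distributions, and $\psi$ is a solution. If $F=0$, then $\|\psi^\eps(t)\|_{L^2}\leq\|u_0\|_{L^2}=\|\psi(t)\|_{L^2}$, so the convergence is strong.
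\end{proof}

We denote the solution with $F=0$ by $\Psi(u_0,V)$. Its current is divergence free, so its restriction to $C(B,I)$ depends only on $\one_Bu_0$ for given $V$.

\begin{rmk}\label{rmk:cone}
We will use the following local form of uniqueness. Let $C=C(B,I)$. Suppose that $\psi$ is weakly continuous in $L^2$ and solves $\cD\psi=iV\beta\psi$ in $C$, with $\one_C\psi\in\cS$ and with $W=\one_CV\in\cP(I)$ real. Then
\begin{equation}\label{eq:restr}
\psi=\Psi(\one_B\psi(t_0),W)\quad\text{in }C .
\end{equation}
Indeed, let $\chi\in\cS$ solve $\cD\chi=iW\beta\psi\in\cN(I)$ with $\chi(t_0)=\one_B\psi(t_0)$. In $C$, the difference $\chi-\psi$ is a free solution with zero data, so it vanishes there. Hence $\cD\chi=iW\beta\chi$.
\end{rmk}

We turn to the Klein-Gordon equation. The next lemma controls the free part of $\phi$ and reduces the remaining estimates to the case $m=0$.

\begin{lem}\label{lem:wave}
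{\it i)} If $(\Box+m^2)w=0$ and $t_0\in[0,T]$, then
\[
\|w\|_{\cP([0,T])}\ls_T\|(w,\partial_tw)(t_0)\|_{H^1\times L^2}.
\]

{\it ii)} If $\psi_1,\psi_2\in\cS$ and $\rho=\one_{[0,T]}\rho(\psi_1,\psi_2)$, then
\[
\sup_{0\leq t\leq T}\|E_m\rho(t)\|_{L^2}+\|(E_m-E_0)\rho\|_{\cP([0,T])}\ls_T\|\psi_1\|_\cS\|\psi_2\|_\cS .
\]
\end{lem}
\begin{proof}
First let $\Box w=0$ with Schwartz data. Polar coordinates in the Fourier integral and Plancherel's theorem in the radial variable give
\[
w(t,x)=\int_{\Sp^2}g(t+x\cdot\omega,\omega)\,d\omega,\qquad\|g\|_{L^2(\R\times\Sp^2)}\ls\|\partial w(t_0)\|_{L^2}.
\]
Along a curve we have $\frac{d}{dt}(t+x(t)\cdot\omega)=1+v\cdot\omega$ and
\begin{equation}\label{eq:dop}
1-|v|^2\leq2(1+v\cdot\omega).
\end{equation}
By Cauchy-Schwarz, $\int_\gamma|w|\,ds\ls T^{\frac12}\|g\|_{L^2}$ for every curve in $[0,T]\times\R^3$. By density and Duhamel's formula, any $w$ satisfies
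\begin{equation}\label{eq:wave}
\|w\|_{\cP([0,T])}\ls T^{\frac12}\big(\|(w,\partial_tw)(t_0)\|_{H^1\times L^2}+\|\Box w\|_{L^1([0,T];L^2)}\big).
\end{equation}
This implies i).

For ii), let $h$ be a Schwartz function and let $w$ be the free Klein-Gordon wave with data $(0,-h)$ at time $t$. By \eqref{eq:prod} and i),
\[
\Big|\int E_m\rho(t)\,h\,dx\Big|=\Big|\int_0^t\!\!\int\rho\,w\,dxdt'\Big|\ls_T\|\psi_1\|_\cS\|\psi_2\|_\cS\|h\|_{L^2}.
\]
This is the first bound. The second one follows from \eqref{eq:wave}, since $\Box(E_m-E_0)\rho=-m^2E_m\rho$.
\end{proof}

\section{Nonlinear estimates and the proof of the main results}\label{sect:nl}

\subsection{Estimates for the scalar field}
Let $X(I)$ be the space of all $\psi\in\cS$ with $\cD\psi\in\cN(I)$, with the norm $\|\psi\|_X=\|\psi\|_\cS+\|\cD\psi\|_\cN$. The first estimate concerns the field generated during $I$. It contains \eqref{eq:intro}.

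\begin{pro}\label{pro:main}
{\it i)} If $V\in\cP(I)$ is real and $\psi=\Psi(u_0,V)$, then
\begin{equation}\label{eq:sharp}
\|E_0(\one_I\rho(\psi))\|_{\cP(I)}\leq\frac{\|u_0\|_{L^2}^2}{4\pi}\big(1+\|V\|_\cP\big).
\end{equation}

{\it ii)} If $I\subset[0,T]$ and $\psi_1,\psi_2\in X(I)$, then
\begin{equation}\label{eq:bil}
\|E_m(\one_I\rho(\psi_1,\psi_2))\|_{\cP(I)}\ls_T\|\psi_1\|_X\|\psi_2\|_X .
\end{equation}
\end{pro}
\begin{proof}
{\it The smooth case.} Let $\psi,F,\theta,\Phi$ be as in Subsection \ref{subsect:cone}, and let $\gamma$ be a curve in $(0,t_1]\times\R^3$. Apply Lemma \ref{lem:cone} at $z=\gamma(t)$, multiply by $(1-|v(t)|^2)^{\frac12}$ and use Lemma \ref{lem:sphere}. Integration in $t$ and Cauchy-Schwarz give
\[
4\pi\int_\gamma|\Phi|\,ds\leq Y_0+2Y_1^{\frac12}Y_2^{\frac12},
\]
where, with $w=1+v(t)\cdot\omega$,
\begin{gather*}
Y_0=\int w\,t^2\,|P_-\psi(0,x(t)+t\omega)|^2\,d\omega dt,\\
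Y_1=\int w|G|^2\,d\omega d\sigma dt,\qquad Y_2=\int w|H|^2\,d\omega d\sigma dt .
\end{gather*}
The map $(t,\omega)\mapsto x(t)+t\omega$ is injective with Jacobian $wt^2$, so $Y_0\leq\|\psi(0)\|_{L^2}^2$. In $Y_1$ and $Y_2$ we substitute $y=(t-R,x(t)+R\omega)$. By \eqref{eq:jac} and \eqref{eq:R}, $dy=wR^2\kappa^{-1}d\omega d\sigma dt$. Hence
\[
Y_1=\int_U\kappa^{-1}|P_-\alpha(\partial\theta)\psi|^2\,dy,\qquad Y_2=\int_U\kappa^{-1}|P_-F|^2\,dy ,
\]
where $U\subset[0,t_1]\times\R^3$ and $\omega$ is now a function of $y$. Put
\[
Y=\int_0^{t_1}\!\!\int\partial\theta\cdot J_\psi\,dxdt .
\]

If $F=iV\beta\psi$ with $|V|\leq|\partial\theta|_\Gamma$, then $|P_-F|\leq|\partial\theta|_\Gamma|P_+\psi|$, and \eqref{eq:schur} gives $Y_1+Y_2\leq Y$. In this case
\begin{equation}\label{eq:sm1}
4\pi\|\Phi\|_{\cP([0,t_1])}\leq\|\psi(0)\|_{L^2}^2+Y .
\end{equation}
If instead $F$ satisfies \eqref{eq:N} with $n=\partial\theta$, the choice $\xi=P_-F$ gives $|P_-F|^2\leq\kappa f^2$. Also $Y_1\leq Y$ by \eqref{eq:schur}. In this case
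\begin{equation}\label{eq:sm2}
4\pi\|\Phi\|_{\cP([0,t_1])}\leq\|\psi(0)\|_{L^2}^2+2Y^{\frac12}\|f\|_{L^2}.
\end{equation}
Both bounds hold with any initial time in place of $0$.

{\it Proof of i).} Take the clock $n$ from Lemma \ref{lem:clock} and its function $\tau$. Put $t_\eps=t_0-2\eps$. Let $\zeta(t)$ be smooth and non-decreasing, with $\zeta=0$ for $t\leq t_\eps$ and $\zeta=1$ for $t\geq t_0-\eps$. Define
\begin{equation}\label{eq:theta}
\theta=\zeta\tau_\eps+\eps(t-t_\eps).
\end{equation}
Then $\theta$ vanishes at $t=t_\eps$, its gradient lies in the interior of $\Gamma$, and $\partial\theta-n_\eps\in\Gamma$ for $t\geq t_0-\eps$. By \eqref{eq:len}, $|V_\eps|\leq|\partial\theta|_\Gamma$. We apply \eqref{eq:sm1}, with initial time $t_\eps$, to the smooth solution $\psi^\eps$ from Lemma \ref{lem:lin}. As $\partial(\zeta\tau_\eps)$ is a clock of length $\|V\|_\cP$,
\[
Y\leq\big(\|V\|_\cP+\eps(t_1-t_\eps)\big)\|u_0\|_{L^2}^2 .
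\]
Now $\one_{[t_\eps,t_1]}\rho(\psi^\eps)\to\one_I\rho(\psi)$ in $L^1$, and $E_0$ is bounded in $L^1$ on bounded time intervals. So \eqref{eq:sharp} follows from Lemma \ref{lem:P} ii).

{\it Proof of ii).} By polarization and Lemma \ref{lem:wave} ii) we may assume $\psi_1=\psi_2=\psi$ and $m=0$. Take $f,n$ as in \eqref{eq:N} for $F=\cD\psi$, and define $\theta$ by \eqref{eq:theta} with the function $\tau$ of this clock. By \eqref{eq:Nmol} we can apply \eqref{eq:sm2} to $\psi_\eps$. In the limit $\eps\to0$ we obtain
\[
4\pi\|E_0(\one_I\rho(\psi))\|_{\cP(I)}\leq\|\psi\|_\cS^2+2\|\psi\|_\cS\|f\|_{L^2},
\]
and it remains to take the infimum over $f$.
\end{proof}

The second estimate concerns the field generated before $I$. It does not use the Dirac equation.

\begin{pro}\label{pro:past}
For $0\leq t_0\leq T$ and $\psi_1,\psi_2\in\cS$,
\[
\|E_m(\one_{[0,t_0]}\rho(\psi_1,\psi_2))\|_{\cP([t_0,T])}\ls_T\|\psi_1\|_\cS\|\psi_2\|_\cS .
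\]
\end{pro}
\begin{proof}
By Lemma \ref{lem:wave} ii) we may assume $m=0$. Shift time so that $t_0$ becomes $0$, and let $\rho$ be a Borel representative of the source. Let $\gamma$ be a curve in $\{t>0\}$. By \eqref{eq:kirch} and \eqref{eq:jac},
\[
\int_\gamma E_0|\rho|\,ds=\int|\rho|\,w_\gamma\,dy,\qquad
w_\gamma(t-r,x(t)+r\omega)=\frac{(1-|v|^2)^{\frac12}}{4\pi r(1+v\cdot\omega)} .
\]
Here we set $w_\gamma=0$ at points which are not of this form, and outside $[-T,0)\times\R^3$. By \eqref{eq:prod} and Lemma \ref{lem:P} i) it suffices to prove that $\int_{\gamma'}w_\gamma\,ds\leq\frac14$ for every curve $\gamma'(t')=(t',x'(t'))$ in $\{t'<0\}$.

The times $t'$ for which the forward light cone of $\gamma'(t')$ meets $\gamma$ form an interval. On it, define $t=t(t')$ by $r=t-t'=|x'(t')-x(t)|$. If $v'$ is the velocity of $\gamma'$, differentiation gives
\[
\dot t=\frac{1+v'\cdot\omega}{1+v\cdot\omega}>0 .
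\]
We use \eqref{eq:dop} for $v$ and $v'$, and then the inequality of arithmetic and geometric means:
\begin{align*}
w_\gamma\,(1-|v'|^2)^{\frac12}&\leq\frac{\dot t^{\frac12}}{2\pi(t+|t'|)}
\leq\frac{\dot t\,(|t'|/t)^{\frac12}+(t/|t'|)^{\frac12}}{4\pi(t+|t'|)}\\
&=\frac1{2\pi}\frac{d}{dt'}\arctan\sqrt{t/|t'|}.
\end{align*}
The integral of the last expression is at most $\frac14$.
\end{proof}

\subsection{The local problem}
In the next statement $V_0$ stands for the free field together with the field generated in the past. It need not be small, even on short intervals.

\begin{pro}\label{pro:local}
For $T>0$ there is $c=c(T,m)>0$ with the following property. Let $I\subset[0,T]$, let $K\subset I\times\R^3$ be measurable, and let $A>1$. Suppose that $u_0\in L^2$ and the real function $V_0\in\cP(I)$ satisfy
\begin{equation}\label{eq:small}
\|V_0\|_\cP<A-1,\qquad q:=\sup_{x\in\R^3}\|u_0\|_{L^2(B(x,4|I|))}^2<cA^{-2}.
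\end{equation}
Then the equation
\begin{equation}\label{eq:fix}
W=\one_K\Big(V_0+E_m\big(\one_I\rho(\Psi(u_0,W))\big)\Big)
\end{equation}
has exactly one real solution with $\|W\|_\cP\leq A$. Both $W\in\cP(I)$ and $\Psi(u_0,W)\in\cS$ depend smoothly on $(u_0,V_0)$.
\end{pro}
\begin{proof}
Let $\mathcal T(W)$ be the right hand side of \eqref{eq:fix}, and let $W,W'$ have norm at most $A$. Fix $x$, put $B=B(x,4|I|)$, and let $\chi=\Psi(\one_Bu_0,W)$ and $\chi'=\Psi(\one_Bu_0,W')$. Then
\begin{equation}\label{eq:diff}
\cD(\chi-\chi')=iW\beta(\chi-\chi')+i(W-W')\beta\chi' .
\end{equation}
Lemma \ref{lem:lin} and \eqref{eq:prod} give
\[
\|\chi\|_X+\|\chi'\|_X\leq4Aq^{\frac12},\qquad\|\chi-\chi'\|_X\leq5Aq^{\frac12}\|W-W'\|_\cP .
\]
By finite speed of propagation, replacing $u_0$ by $\one_Bu_0$ does not change $\mathcal T(W)$ in $C(B,I)$. Hence \eqref{eq:bil} and \eqref{eq:loc} imply
\begin{align*}
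\|\mathcal T(W)-\one_KV_0\|_\cP&\ls_TA^2q,\\
\|\mathcal T(W)-\mathcal T(W')\|_\cP&\ls_TA^2q\,\|W-W'\|_\cP .
\end{align*}
For small $c$, the map $\mathcal T$ is a contraction of the closed ball of radius $A$ into its interior.

The map $\Psi$ is linear in $u_0$. Iterating \eqref{eq:diff} expands $\Psi(u_0,W')$ in a power series in $W'-W$, which converges in $\cS$ for $\|W'-W\|_\cP<\frac12$. By the equation and \eqref{eq:prod}, $\Psi$ is then smooth with values in $X(I)$. So $\mathcal T$ is smooth in $(u_0,V_0,W)$, and the uniform contraction principle gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We start with bounds which hold for every charge class solution. By Definition \ref{def:sol} a), the inequality \eqref{eq:flux} holds without its last term for almost all $t_\pm$. So $\psi$ has finite $\cS$-norm on compact time intervals. By b) and Remark \ref{rmk:cone}, $\psi$ is right-continuous in $L^2$. Letting $t_-\downarrow0$ we conclude that, on the whole interval of existence,
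\begin{equation}\label{eq:ap}
\sup_t\|\psi(t)\|_{L^2}\leq\|\psi\|_\cS\leq\|\psi_0\|_{L^2}.
\end{equation}
For $0\leq t_0\leq T$ put
\[
V^{t_0}=\phi^{\lin}-M+E_m(\one_{[0,t_0]}\rho(\psi)).
\]
By \eqref{eq:ap}, Lemma \ref{lem:wave} i) and Proposition \ref{pro:past},
\begin{equation}\label{eq:past}
\|V^{t_0}\|_{\cP([t_0,T])}\leq A_T,
\end{equation}
where $A_T$ depends only on $T$, the masses and the norms of the data. On $I=[t_0,t_1]$ we have $V=V^{t_0}+E_m(\one_I\rho(\psi))$.

\medskip
{\bf Step 1: Uniqueness.} We prove a local statement. Let $K=C(B,[0,T])$. We call $(\psi,V)$ a \emph{solution in $K$} if $\psi$ is weakly continuous in $L^2$, $\one_K\psi\in\cS$, the system \eqref{DKGf} holds in $K$, and $\one_KV$ has property b) of Definition \ref{def:sol}. We claim that two solutions in $K$ with the same data on $B$ agree in $K$.

Otherwise, let $t_0$ be the last time up to which they agree. By weak continuity the spinors have the same restriction $u_0$ to the section of $K$ at time $t_0$, and we extend $u_0$ by zero. The two functions $V^{t_0}$ agree in $K$. Let $I=[t_0,t_0+\delta]$. For small $\delta$, Remark \ref{rmk:cone} shows that both functions $W=\one_K\one_IV$ solve \eqref{eq:fix} for the set $K\cap(I\times\R^3)$, with the same $u_0$ and $V_0=\one_K\one_IV^{t_0}$. By b) and Proposition \ref{pro:past}, their norms and that of $V_0$ are less than $A-1$ for some $A$ independent of small $\delta$. As $u_0\in L^2$, condition \eqref{eq:small} holds if $\delta$ is small enough. So the potentials agree in $K$ up to time $t_0+\delta$, and by \eqref{eq:restr} so do the spinors. This is a contradiction. The case $B=\R^3$ gives uniqueness in Theorem \ref{thm:main}.

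\medskip
{\bf Step 2: Global existence.} Proposition \ref{pro:local}, with $I=[0,\delta]$, $K=I\times\R^3$ and $V_0=\one_I(\phi^{\lin}-M)$, gives a charge class solution for a short time. The weak continuity of $\phi$ in $L^2$ follows from Lemma \ref{lem:wave} ii), since $E_m\rho$ is continuous in $H^{-2}$ for $\rho\in L^\infty_tL^1_x$. By Step 1 there is a maximal solution on some interval $[0,t_0)$. Suppose that $t_0<\infty$.

By \eqref{eq:ap} and Lemma \ref{lem:wave} ii), $\psi$ and $\phi$ are bounded in $L^2$. Hence $\partial_t\psi$ is bounded in $H^{-2}$, and $\psi(t)$ has a weak limit $u_0\in L^2$ as $t\uparrow t_0$. The bound \eqref{eq:past} holds with $T=t_0+1$. So Proposition \ref{pro:local} applies with $V_0=\one_IV^{t_0}$ and $A=A_T+2$ on a sufficiently short interval $I=[t_0,t_0+\delta]$. Joining the two solutions, we obtain a weakly continuous solution of \eqref{DKGf} on $[0,t_0+\delta)$ with property b). Property a) holds across $t=t_0$, because $\psi$ is right-continuous in $L^2$ at $t_0$ and
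\[
\int\zeta|u_0|^2dx\leq\liminf_{t\uparrow t_0}\int\zeta|\psi(t)|^2dx\qquad\text{for }0\leq\zeta\in C_c(\R^3).
\]
This contradicts maximality.

\medskip
{\bf Step 3: Cones with charge less than $4\pi$.} Let $I=[t_0,t_1]\subset[0,T]$ and $C=C(B,I)$. We claim that
\begin{equation}\label{eq:epsreg}
q:=\|\psi(t_0)\|_{L^2(B)}^2<4\pi\quad\Longrightarrow\quad\|\one_CV\|_\cP\leq\frac{A_T'}{4\pi-q},
\end{equation}
where $A_T'$ has the same dependence as $A_T$.

For $t\in I$ put $W_t=\one_C\one_{[t_0,t]}V$ and $a(t)=\|W_t\|_\cP$. Suppose that $a(t)<\infty$. By Remark \ref{rmk:cone}, $\psi$ agrees with $\chi=\Psi(\one_B\psi(t_0),W_t)$ in $C(B,[t_0,t])$. In this cone we therefore have $V=V^{t_0}+E_m(\one_I\rho(\chi))$. By \eqref{eq:past}, \eqref{eq:sharp} and Lemma \ref{lem:wave} ii),
\[
a(t)\leq A_T+\frac{q}{4\pi}\big(1+a(t)\big)+c_Tq ,
\]
with $c_T$ depending only on $T$ and $m$. So $a(t)$ satisfies the bound in \eqref{eq:epsreg} whenever it is finite. The set of such $t$ is an interval containing $t_0$. It is closed by monotone convergence, and it is open in $I$ by property b). This proves the claim. In addition, $\psi$ agrees in $C$ with a function in $C(\R;L^2)$ whose current is divergence free.

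\medskip
{\bf Step 4: The singular set.} By a), $\nu=-\Div J_\psi$ is a non-negative Radon measure on $(0,\infty)\times\R^3$. Since $\psi$ is right-continuous, for all $0\leq s<t$ and $\zeta\in C_c^1(\R^3)$,
\begin{multline*}
\int\zeta|\psi(s)|^2dx=\int\zeta|\psi(t)|^2dx+\int_{(s,t]\times\R^3}\zeta\,d\nu\\
-\int_s^t\!\!\int\nabla\zeta\cdot\la\psi,\alpha\psi\ra\,dxdt' .
\end{multline*}
Hence the total mass of $\nu$ is at most $\|\psi_0\|_{L^2}^2$, and, as $s\uparrow t$,
\begin{equation}\label{eq:left}
|\psi(s)|^2dx\rightharpoonup|\psi(t)|^2dx+\nu|_{\{t\}\times\R^3}.
\end{equation}
Define $\cZ=\{z:\nu(\{z\})\geq4\pi\}$ and $q_z=\nu(\{z\})$. Then $\#\cZ\leq\|\psi_0\|_{L^2}^2/4\pi$.

Let $z=(t,x)\notin\cZ$ with $t>0$. For small $r$, the limit in \eqref{eq:left} gives mass less than $4\pi$ to the closure of $B=B(x,r)$. So $\|\psi(s)\|_{L^2(B)}^2<4\pi$ for some $s\geq0$ with $t-r<s<t$. The point $z$ lies in the interior of $C(B,[s,s+r])$. By Step 3, assertion ii) holds at $z$, and $\nu$ vanishes near $z$. This proves i) and ii), the case $t=0$ being covered by b).

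\medskip
{\bf Step 5: Dependence on the data and regularity.} Let $K=C(B,[0,T])$ be a cone whose closure does not meet $\cZ$. Then $W=\one_KV$ has finite $\cP$-norm. For bounded $B$ this follows from ii) and compactness. For $B=\R^3$ we use \eqref{eq:loc}: compactness handles bounded $x$, and \eqref{eq:epsreg} with $t_0=0$ gives a uniform bound for large $|x|$.

Let $\chi=\Psi(\psi_0,W)$, which agrees with $\psi$ in $K$ and satisfies \eqref{eq:ap}. Fix $A>\|W\|_\cP+A_T+1$. The set $\chi([0,T])$ is compact in $L^2$. So we can divide $[0,T]$ into finitely many intervals $I_k=[t_k,t_{k+1}]$ such that \eqref{eq:small} holds on $I_k$ for
\[
u_0=\chi(t_k),\qquad V_0=\one_{I_k}\big(\phi^{\lin}-M+E_m(\one_{[0,t_k]}\rho(\chi))\big).
\]
The corresponding solution of \eqref{eq:fix} for the set $K\cap(I_k\times\R^3)$ is $\one_{I_k}W$. By Lemma \ref{lem:wave} and Proposition \ref{pro:past}, $V_0$ depends smoothly on $(\phi_0,\phi_1)$ and on $\one_{[0,t_k]}\chi\in\cS$. Moreover, \eqref{eq:small} is an open condition. Applying Proposition \ref{pro:local} successively on $I_0,I_1,\dots$, we obtain for all nearby data a pair $(\chi,W)$ on $[0,T]$ which depends smoothly on the data in $\cS\times\cP$, with $\chi\in C([0,T];L^2)$. It is a solution in $K$, so by Step 1 it agrees in $K$ with the charge class solution. The choice $B=\R^3$ proves iii).

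To prove iv), let $z$ lie outside the solid forward cones with vertices in $\cZ$. As $\cZ$ is finite, $z$ has a neighbourhood in $\{t\geq0\}$ of the form $K$ above, with bounded $B$. By Step 1 we may cut off the data outside a larger ball, and so assume that they lie in $H^k$ for all $k$. Their translates by $h\in\R^3$ then depend smoothly on $h$ in $L^2\times H^1\times L^2$. By uniqueness, the corresponding solutions are the translates of $(\psi,\phi)$. The preceding paragraph and Lemma \ref{lem:wave} ii) show that
\[
h\mapsto\one_K\,(\psi,\phi)(t,x+h)\in L^\infty_tL^2_x
\]
is smooth near $h=0$. Thus all spatial derivatives of $(\psi,\phi)$ lie in $L^\infty_tL^2_x(K)$, and the equations give the time derivatives. For data in all $H^k$ the same argument applies with $B=\R^3$. \qed

\subsection{Proof of Theorem \ref{thm:type}}
We use two known inequalities on $\R^{1+3}$. The first is the Strichartz estimate $\|E_0f\|_{L^4}\ls\|f\|_{L^{4/3}}$, see \cite{St}. The second is the Carleman estimate of Kenig, Ruiz and Sogge \cite{KRS},
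\begin{equation}\label{eq:KRS}
\|e^{\lambda x_1}u\|_{L^4}\leq c_0\|e^{\lambda x_1}\Box u\|_{L^{4/3}},\qquad\lambda\in\R,\ u\in C_c^\infty(\R^{1+3}).
\end{equation}
By mollification it extends to compactly supported $u\in L^4$ with $\Box u\in L^{4/3}$.

Translate a point $z\in\cZ$ of time $T$ to the origin, and suppose that the assertion fails. By Step 5 above, $\psi$ is bounded in $H^2$ on compact subsets of $[-T,0)$. Hence $\|\psi(t)\|_{H^2}\ls|t|^{-2}$ on $[-T,0)$, where constants may now depend on the solution. Interpolation with the charge gives $\|\nabla\psi\|_{L^2}\ls|t|^{-1}$ and $\|\psi\|_{L^\infty}\ls|t|^{-\frac32}$. The energy inequality for the Klein-Gordon equation gives
\[
\|\partial\phi(t)\|_{L^2}\ls|t|^{-\frac12},\qquad\|\nabla\partial\phi(t)\|_{L^2}\ls|t|^{-\frac32}.
\]
It follows that $\|\phi\|_{L^\infty}+\|\partial_t\psi\|_{L^2}\ls|t|^{-1}$ and $\|\partial\phi\|_{L^6}+\|\phi^2\|_{L^6}\ls|t|^{-\frac32}$. Applying $\partial_t-\alpha\cdot\nabla$ to the Dirac equation, we find
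\[
\Box\psi=\big(i(\partial_t\phi-\alpha\cdot\nabla\phi)\beta-(\phi-M)^2\big)\psi .
\]

Along a sequence $\lambda\to0$, the functions $\lambda^{\frac32}\psi(\lambda t,\lambda x)$ converge in $L^2_{loc}(\R^3)$, locally uniformly in $t<0$, to a limit $\psi_*$. The mass terms disappear in this limit. Passing to a weak limit of the rescaled coefficient, we obtain a matrix-valued function $Q$ such that for $t<0$
\begin{equation}\label{eq:limit}
\Box\psi_*=Q\psi_*,\qquad\|Q(t)\|_{L^6}\ls|t|^{-\frac32},\qquad\|\partial\psi_*(t)\|_{L^2}\ls|t|^{-1}.
\end{equation}
By local conservation of charge and \eqref{eq:left}, the charge of $\psi(t)$ in $\{|x|\leq|t|\}$ is at least $q_z$. For every $r>1$, its charge in $\{|x|\leq r|t|\}$ has upper limit at most $q_z$ as $t\uparrow0$. Hence $\psi_*$ is supported in $\{|x|\leq|t|\}$, and $\|\psi_*(t)\|_{L^2}^2=q_z$. We will show that $\psi_*=0$, which is a contradiction.

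Fix $\eps>0$ and put $u=\zeta(t)\psi_*$, where $\zeta$ is smooth, $\zeta=1$ for $t\leq-2\eps$ and $\zeta=0$ for $t\geq-\eps$. Let $f=\Box u$. By \eqref{eq:limit}, the support property, and the inequalities of H\"older and Sobolev,
\[
\|f(t)\|_{L^2}\ls|t|^{-2},\qquad\|f(t)\|_{L^{4/3}}\ls|t|^{-\frac54}.
\]
So $f\in L^1_tL^2_x\cap L^{4/3}$. The energy of $u$ tends to zero as $t\to-\infty$, and therefore $u=E_0f$. By the Strichartz estimate, $u_k=E_0(\one_{[-k,0]}f)\to u$ in $L^4$ as $k\to\infty$.

Put $s=1-t$ and $d=s^2-|x|^2$. The inversion $(s',x')=(s,x)/d$ maps the cone $\{s>|x|\}$ onto itself, with $s'\pm|x'|=(s\mp|x|)^{-1}$. As functions of $(s',x')$ in this cone define
\[
u'=du,\qquad f'=d^3f,\qquad Q'=d^2Q,
\]
and extend them by zero. This transformation preserves the norms in $L^4$, $L^{4/3}$ and $L^2$, respectively, and it preserves the wave equation inside the cone. The transform of $u_k$ vanishes near the boundary of the cone. Passing to the limit, we see that $\Box u'=f'$ in all of $\R^{1+3}$. On the support of $u$ we have $s-|x|\geq1$, so $u'$ has compact support.

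Consider the part $U'$ of $\supp u'$ where $x_1'>2\eps$. Since $d\geq1$ and $|x'|\leq(s-|x|)^{-1}$, its preimage is contained in
\[
U=\{t\leq-2\eps,\ 0\leq|t|-|x|\leq(2\eps)^{-1}\}.
\]
Thus $f'=Q'u'$ in $U'$. The time slices of $U$ have volume $O(t^2)$, so the $L^2$-norm of $Q(t)$ on them is $O(|t|^{-\frac56})$. Hence $Q'\in L^2(U')$.

Suppose that $U'$ is non-empty, and let $a>2\eps$ be the maximum of $x_1'$ on $\supp u'$. Choose $b\in(2\eps,a)$ so that $c_0\|Q'\|_{L^2(U'\cap\{x_1'>b\})}\leq\frac12$. In \eqref{eq:KRS} the contribution of $\{x_1'>b\}$ can then be absorbed on the left, and for $\lambda>0$
\[
\|e^{\lambda x_1'}u'\|_{L^4}\leq2c_0e^{\lambda b}\|f'\|_{L^{4/3}} .
\]
Letting $\lambda\to\infty$ gives $u'=0$ for $x_1'>b$, contrary to the definition of $a$. So $u'=0$ for $x_1'>2\eps$, and in the same way for $x_1'<-2\eps$. As $\eps>0$ was arbitrary, $\psi_*=0$. \qed

\end{document}
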